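# The Berry–Tabor conjecture for almost every Liouville surface and almost every smooth action Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the local spectral statistics are Poisson for almost every member of several classical families of smooth or real-analytic integrable systems. In particular, the gaps between consecutive levels are exponentially distributed. The families are Liouville billiards, surfaces of revolution, and homogeneous functions of $d\ge2$ action variables. For Liouville tori we obtain the corresponding law with multiplicities. The result on action variables proves the almost-everywhere form of Sinai's lattice point conjecture for smooth and analytic curves.

## 1. Introduction

### 1.1 The problem and previous results

Let $\Pi_\kappa$ be the Poisson process on $\mathbb R$ of intensity $\kappa$. A sequence $\lambda_1\le\lambda_2\le\cdots\to\infty$ has *local limit* $\Xi$ if, for $E$ uniform in $[0,T]$, the point process $\sum_j\delta_{\lambda_j-E}$ converges in distribution to $\Xi$ as $T\to\infty$. The sequence is *Poissonian of density* $\kappa>0$ if $\#\{\lambda_j\le T\}\sim\kappa T$ and its local limit is $\Pi_\kappa$.

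A Poissonian sequence obeys the exponential gap law
$$\frac1n\#\{j\le n:\lambda_{j+1}-\lambda_j>s\}\longrightarrow e^{-\kappa s}\qquad(s>0).\tag{1}$$
Indeed, up to $o(1)$, the convex function $s\mapsto\lambda_n^{-1}\sum_{j<n}(\lambda_{j+1}-\lambda_j-s)_+$ is the probability that $(E,E+s)$ contains no level when $T=\lambda_n$. It therefore tends to $e^{-\kappa s}$, and by convexity its one-sided derivatives converge too.

Berry and Tabor [BT] conjectured in 1977 that the spectrum of a generic integrable system is Poissonian once symmetries are removed. The previous results are of three kinds.

* **Pair correlation** is known to be Poisson for almost all flat 2-tori (Sarnak [Sa]) and for Diophantine ones (Eskin–Margulis–Mozes [EMM], with a rate in [LMW]). It is also known for tori with flux (Marklof [M2]), Diophantine three-dimensional boxes (Kim–Marklof–Welsh [KMW]), and the three-particle Sutherland model (Lutsko [Lu]).
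* **Some higher correlations.** VanderKam [V] obtained the $k$-point correlation for almost all flat tori of dimension at least $2k$. Aistleitner–Blomer–Radziwiłł [ABR] obtained an averaged triple correlation in dimension two.
* **Poisson counts for rough curves.** Sinai conjectured that the number of lattice points in a thin strip of fixed area along a dilated generic curve is asymptotically Poisson. Sinai [Si], Major [Ma] and Minami [Mi] proved this for certain random curves. These curves are not twice differentiable (see [M1]), so the results do not apply to smooth systems.

To my knowledge, (1) has not been proved for the Laplacian of any smooth compact manifold, explicit or generic; compare the introduction of [KMW].

### 1.2 New results

Sarnak [Sa] showed that pair correlation fails to exist for Baire-generic flat tori, so we understand "generic" in the sense of measure.

Let $\mathcal X$ be a space of smooth functions on a compact manifold, with the $C^\infty$ topology. A *probe* is a sequence $\phi_j\in\mathcal X$ with dense linear span and with $\sum_j\|\phi_j\|_{C^r}<\infty$ for every $r$. Give $\Omega=(-1,1)^{\mathbb N}$ the product topology and the product of the uniform probability measures, and set
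$$f_\omega=f_0+\sum_j\omega_j\phi_j .$$
A property holds for **almost every positive $f$** if, for *every* base point $f_0$ and *every* probe, it holds for almost every $\omega$ such that $f_\omega>0$.

This is a strong form of prevalence [HSY]. The $\phi_j$ may decay arbitrarily fast, so arbitrarily small real-analytic perturbations are included.

A *Liouville metric* on $X\times Y$ is a metric
$$\big(U(x)+V(y)\big)\big(\alpha(x)^2dx^2+\beta(y)^2dy^2\big),\qquad U+V>0.\tag{2}$$
In (a) and (c) below, $U$ and $V$ are arbitrary fixed smooth functions with finitely many critical points and $U+V>0$. We also allow $V$ to be constant.

**Theorem 1.**

**(a) Liouville billiards.** *Let $X,Y$ be compact intervals. For almost every positive $(\alpha,\beta)\in C^\infty(X)\times C^\infty(Y)$, the Dirichlet spectrum of (2) is Poissonian of density $\mathrm{Area}/4\pi$.*

**(b) Surfaces of revolution.** *Let $dx^2+a(x)^2dy^2$, with $0<x<\ell$ and $y\in\mathbb R/2\pi\mathbb Z$, be a smooth metric on $S^2$ such that $a$ has finitely many critical points. Let $\mathcal X$ consist of the smooth rotation-invariant functions vanishing at the poles. For almost every positive $f\in1+\mathcal X$, the eigenvalues of $f^2dx^2+a^2dy^2$ with angular momentum $m\ge0$ form a Poissonian sequence of density $\mathrm{Area}/8\pi$.*

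**(c) Liouville tori.** *Let $X,Y$ be circles. For almost every positive $(\alpha,\beta)\in C^\infty(X)\times C^\infty(Y)$, the spectrum of (2) has local limit $2\Pi_{\kappa_2}+4\Pi_{\kappa_4}$. The two processes are independent, the coefficients denote multiplicities, $2\kappa_2+4\kappa_4=\mathrm{Area}/4\pi$, and*
$$\kappa_4=\frac1{16\pi^2}\int_{-\min V}^{\min U}\iint_{X\times Y}\frac{(U+V)\,\alpha\beta}{\sqrt{(U-c)(V+c)}}\,dx\,dy\,dc .$$

In (b), the restriction $m\ge0$ only removes the exact degeneracy $m\leftrightarrow-m$. In (a), nothing is removed.

For example, on $[0,1]^2$ take $U+V=1+x+y$ and
$$\alpha=3+\sum_{j\ge0}\omega_j\frac{x^j}{j!},\qquad\beta=3+\sum_{j\ge0}\omega_j'\frac{y^j}{j!}.$$
For almost all coefficients in $(-1,1)$, the full Dirichlet spectrum satisfies (1).

Write $\hat x=x/|x|$.

**Theorem 2.** *Let $d\ge2$, $\mu\in\mathbb R^d$ and $\gamma\ne0$. Let $\Gamma\subset S^{d-1}$ be a nonempty open set with null boundary. For almost every positive $f\in C^\infty(S^{d-1})$, the numbers*
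$$|p|^d f(\hat p)^\gamma,\qquad p\in(\mathbb Z^d+\mu)\setminus\{0\},\quad\hat p\in\Gamma,$$
*arranged in increasing order, form a Poissonian sequence of density $d^{-1}\int_\Gamma f^{-\gamma}$.*

For $\gamma=d/s$ these are the unfolded levels of the Hamiltonian $H(I)=|I|^sf(\hat I)$, which is the setting of [BT].

For Sinai's problem take $d=2$ and $\gamma=-2$. A point $p$ lies between the polar curves $r=(u+c_1/u)f$ and $r=(u+c_2/u)f$ exactly when $|p|^2f(\hat p)^{-2}-u^2$ lies between $2c_1+c_1^2/u^2$ and $2c_2+c_2^2/u^2$. A local limit is unchanged if $E/T$ is given a fixed continuous density on a compact interval. So for $u$ uniform in $[a_1L,a_2L]$ and $L\to\infty$, the number of lattice points in this strip with direction in $\Gamma$ is asymptotically Poisson with mean $(c_2-c_1)\int_\Gamma f^2$.

These are almost-everywhere theorems, and they use infinitely many parameters. They do not settle the conjecture for flat tori or for an individually specified metric. We also do not claim convergence of the unbounded higher correlation sums.

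### 1.3 Method

The starting point is an idea of Ingremeau and Rivera [IR]. They write a propagated Lagrangian state as a sum of WKB branches, each depending on the initial phase at a different point. Jets of a function at distinct points can be varied independently. Hence, for a generic phase, any finite number of branches become independent, and a classical limit theorem yields a Gaussian field.

We apply this principle to the spectrum. The branches become Bohr–Sommerfeld levels on different invariant tori, and the limit law becomes Poisson.

As in the work of Sinai and Major, we compute factorial moments from joint densities. For smooth data these densities degenerate when tori approach one another. We deal with this by deleting every level that has a neighbour on a nearby torus. Controlling the deletion requires an estimate for just *one* close pair, so larger clusters never have to be counted.

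## 2. A general criterion

Let $d\ge2$, and let $\mathbb S$ be a disjoint union of finitely many copies $S_b$ of $S^{d-1}$. Each lies in its own copy of $\mathbb R^d$, which carries a shifted lattice $\mathbb Z^d+\mu_b$. Let $\Lambda$ be the disjoint union of these lattices, with any origin removed.

We write $|\theta-\theta'|$ for the chordal distance, set equal to $2$ for points on different copies. A tuple in $\mathbb S$ is *$\rho$-separated* if its mutual distances are at least $\rho$. A tuple in $\Lambda$ is $\rho$-separated if its directions are.

Let $\mathcal G\subset\Omega\times\mathbb S$ be open, with slices $\mathcal G_\omega$. Let $F:\mathcal G\to(0,\infty)$ be continuous, with continuous partial derivatives of all orders in $\theta$ and the $\omega_j$. Extend it by $F_\omega(x)=|x|^dF_\omega(\hat x)$. In the coordinates $(s,\theta)=(F_\omega(x),\hat x)$, Lebesgue measure is $ds\,d\nu_\omega(\theta)$, where $\nu_\omega$ has density $1/(d\cdot F_\omega)$ on $\mathcal G_\omega$.

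Our hypothesis says that the parameters move all multijets freely.

**(ND)** *For every $\omega$, no nonzero distribution with finite support in $\mathcal G_\omega$ annihilates all the functions $\partial_{\omega_j}F_\omega$.*

**Theorem 3.** *Assume (ND). For almost every $\omega$, and every $g\in C_c(\mathbb R\times\mathcal G_\omega)$ with $0\le g\le1$,*
$$\frac1T\int_0^T\prod_{p\in\Lambda,\ \hat p\in\mathcal G_\omega}\big(1-g(F_\omega(p)-E,\hat p)\big)\,dE\longrightarrow\exp\Big(-\int g\,ds\,d\nu_\omega\Big).\tag{3}$$

Convergence of Laplace functionals is equivalent to convergence in distribution [Ka, Ch. 4]. So (3) says that the points $(F_\omega(p)-E,\hat p)$ converge to the Poisson process of intensity $ds\,d\nu_\omega$ on $\mathbb R\times\mathcal G_\omega$.

**Proof of Theorem 2.** Take $\mathcal G=\{\omega:f_\omega>0\}\times S^{d-1}$ and $F_\omega=f_\omega^\gamma$. The functions $\partial_{\omega_j}F_\omega=\gamma f_\omega^{\gamma-1}\phi_j$ have dense span, so (ND) holds. Restrict the marks to $\Gamma$ and then forget them. The counting asymptotic holds because $\{x:F_\omega(x)\le1,\ \hat x\in\Gamma\}$ is Jordan measurable. ∎

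## 3. Proof of Theorem 3

### 3.1 Reductions

For numbers in $[0,1]$,
$$\Big|\prod(1-a_j)-\prod(1-b_j)\Big|\le\sum|a_j-b_j|.\tag{4}$$
Only $O(T)$ levels below $T$ have direction in a given compact subset of $\mathcal G_\omega$. By uniform approximation from a countable family, it therefore suffices to treat one $g\in C_c^\infty(\mathbb R\times\mathbb S;[0,1])$, on the open set of $\omega$ for which $\operatorname{supp}g\subset\mathbb R\times\mathcal G_\omega$.

Put
$$g_p=g(F_\omega(p)-E,\hat p),\qquad Z=\prod_p(1-g_p),\qquad I=\int g\,ds\,d\nu_\omega,\qquad\langle\,\cdot\,\rangle=\frac1T\int_T^{2T}\!\cdot\;dE .$$
Fix $\omega^0$ in that open set and an integer $r\ge1$. We shall prove that, for almost every $\omega$ in a neighbourhood of $\omega^0$,
$$\limsup_{T\to\infty}\Big|\langle Z\rangle-\sum_{k<r}\frac{(-I)^k}{k!}\Big|\le\frac{I^r}{r!}.\tag{5}$$
For each $r$, countably many such neighbourhoods cover the open set. Letting $r\to\infty$ gives $\langle Z\rangle\to e^{-I}$ almost surely, and a dyadic decomposition of $[0,T]$ gives (3).

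Set $N=2r$. Choose a compact $K\subset\mathcal G_{\omega^0}$ and a function $g^+\in C_c^\infty(\mathbb R\times\operatorname{int}K;[0,1])$ equal to $1$ on $\operatorname{supp}g$.

### 3.2 Joint densities

We use Kergin interpolation [Ke, MM]. For points $z_1,\dots,z_k$, not necessarily distinct, in a convex open subset of Euclidean space, there is a linear map $\mathcal K_z$ from $C^{k-1}$ to the polynomials of degree less than $k$ with these properties:

* $\mathcal K_z\varphi(z_i)=\varphi(z_i)$ for all $i$;
* $\mathcal K_z\varphi$ is jointly continuous in $(z,\varphi)$;
* if all the $z_i$ coincide, $\mathcal K_z\varphi$ is the Taylor polynomial there.

Gass–Stecconi [GS] and Ancona–Letendre [AL] use it in a similar way to control degeneracy near a diagonal.

**Lemma 4.** *There are $n$, $C$ and a neighbourhood $\mathcal O$ of $\omega^0$, with $\mathcal O\times K\subset\mathcal G$, such that the following holds. For $\omega\in\mathcal O$, $\theta_1,\dots,\theta_N\in K$ and $\varphi\in C^\infty(\mathbb S)$, there is $v\in\mathbb R^n$ with*
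$$|v|\le C\|\varphi\|_{C^N},\qquad\sum_{j\le n}v_j\,\partial_{\omega_j}F_\omega(\theta_i)=\varphi(\theta_i)\quad(1\le i\le N).$$

*Proof.* Fix $\theta^0\in K^N$. Group its equal entries, and choose a convex chart around each distinct point. For $\theta$ near $\theta^0$, let $\mathcal K_\theta\varphi$ be the list of Kergin interpolants of the groups.

At $\theta^0$ this is a list of Taylor polynomials at distinct points. By (ND), the map $v\mapsto\mathcal K_\theta\sum_{j\le n}v_j\partial_{\omega_j}F_\omega$ is therefore onto at $(\omega^0,\theta^0)$ for large $n$. By continuity it has a uniformly bounded right inverse for nearby $(\omega,\theta)$. Apply this inverse to $\mathcal K_\theta\varphi$. Finally, cover $K^N$ by finitely many such neighbourhoods. ∎

Increasing $n$, choose an open box $\mathcal B\Subset(-1,1)^n$ containing $(\omega^0_1,\dots,\omega^0_n)$ such that $\omega\in\mathcal O$ whenever $t=(\omega_1,\dots,\omega_n)\in\overline{\mathcal B}$. By Fubini's theorem we may freeze the remaining coordinates, and we write $F_t$ and $\nu_t$.

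Fix $0\le\chi\in C_c^\infty(\mathcal B)$ and write $\mathbf E\,Q=\int Q\,\chi(t)\,dt$. Implied constants may depend on all the data fixed so far. They do not depend on $T$, on the energies, or on the scales $\rho,\tau\in(0,1]$. Put
$$L=2N(N+2),\qquad R=T^{1/d},$$
and assume that $T$ is large.

**Lemma 5.** *Let $\theta=(\theta_1,\dots,\theta_k)\in K^k$ be $\rho$-separated.*

*(i) If $k\le N$, the image of $\chi\,dt$ under $t\mapsto(F_t(\theta_i))_{i\le k}$ has a density $D(y;\theta)$ with*
$$|D|+|\nabla_yD|+|\nabla_\theta D|\lesssim\rho^{-L}.$$

*(ii) Let $k<N$, $\theta_0\in K$ and $0<\delta=|\theta_0-\theta_1|\le\rho/4$. Append the coordinate $(F_t(\theta_0)-F_t(\theta_1))/\delta$ to this map. The image of $\chi\,dt$ then has a density that is $O(\rho^{-L})$, uniformly in $\delta$.*

*Proof.* Call the map $\Psi(t)$. In both cases its $t$-derivatives of each order are bounded uniformly in the points.

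Choose bump functions $\eta_i$ that equal $1$ within distance $\rho/4$ of $\theta_i$, vanish beyond distance $\rho/2$, and have $C^N$ norm $O(\rho^{-N})$. Given a vector $\xi$, apply Lemma 4 to
$$\varphi(\vartheta)=\sum_{i=1}^k\xi_i\eta_i(\vartheta)+\xi_0\,\eta_1(\vartheta)\,\frac{(\vartheta-\theta_1)\cdot(\theta_0-\theta_1)}\delta ,$$
omitting the last term in case (i). At each $t$ we obtain $v$ with $\partial_v\Psi=\xi$ and $|v|\lesssim\rho^{-N}|\xi|$. Hence
$$|\nabla_t(\xi\cdot\Psi)|\gtrsim\rho^{N}|\xi| .$$
Integrating by parts $N+2$ times gives
$$|\mathbf E\,e^{i\xi\cdot\Psi}|\lesssim\rho^{-L}(1+|\xi|)^{-N-2}.$$
In case (i), a $\theta$-derivative multiplies the amplitude by a smooth function whose $t$-derivatives are $O(|\xi|)$. The same bound then holds with exponent $-N-1$. Since $\xi$ has at most $N$ components, Fourier inversion proves both claims. ∎

### 3.3 Two lattice point estimates

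**Lemma 6 (separated tuples).** *Let $k\le N$, $g_1,\dots,g_k\in\{g,g^+\}$ and $E_1,\dots,E_k\in[T,2T]$. Let $\psi:\mathbb S^k\to[0,1]$ be smooth and supported on $\rho$-separated tuples, with $|\nabla\psi|\lesssim1/\rho$. Then*
$$\mathbf E\sum_{p_1,\dots,p_k\in\Lambda}\psi(\hat p_1,\dots,\hat p_k)\prod_ig_i(F_t(p_i)-E_i,\hat p_i)=\mathbf E\int\psi(\theta)\prod_ig_i(s_i,\theta_i)\,ds_i\,d\nu_t(\theta_i)+O(\rho^{-L-1}R^{-1}).$$

*Proof.* For real vectors $x_i$ put $Q(x)=\psi(\hat x)\,\mathbf E\prod_ig_i(F_t(x_i)-E_i,\hat x_i)$. This smooth function vanishes unless all $|x_i|\asymp R$. By a change of variables,
$$Q(x)=\psi(\hat x)\prod_i|x_i|^{-d}\int_{\mathbb R^k}D\Big(\Big(\frac{E_i+s_i}{|x_i|^d}\Big)_i;\hat x\Big)\prod_ig_i(s_i,\hat x_i)\,ds .$$
Lemma 5(i) gives $|\nabla Q|\lesssim\rho^{-L-1}T^{-k}R^{-1}$. The support of $Q$ meets $O(T^k)$ unit cubes, so $\sum Q=\int Q+O(\rho^{-L-1}R^{-1})$. In $\int Q$, exchange the $x$- and $t$-integrals and use the coordinates $(F_t(x_i)-E_i,\hat x_i)$. ∎

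Let $P=P(t,E)=\{p:g_p>0\}$.

**Lemma 7 (one close pair).** *Let $k<N$, $E\in[T,2T]$ and $2\tau\le\rho/4$. Let $\mathcal N$ count the tuples $(p_1,\dots,p_k,q)\in P^{k+1}$ such that $(p_1,\dots,p_k)$ is $\rho$-separated, $q\ne p_1$, and $|\hat q-\hat p_1|\le2\tau$. Then*
$$\mathbf E\,\mathcal N\lesssim\rho^{-L}\tau^{d-1}.$$

*Proof.* Consider a tuple that is counted for some $t$, and put $\delta=|\hat q-\hat p_1|$. All its points have norm $\asymp R$. From $F_t(q)-F_t(p_1)=O(1)$ we get $\big||q|^d-|p_1|^d\big|\lesssim T\delta+1$. Thus
$$|q-p_1|\lesssim R\delta+R^{1-d}.$$
But $q-p_1$ is a nonzero integer vector and $d\ge2$. For large $T$ it follows that
$$1\le|q-p_1|\lesssim R\delta\lesssim R\tau .$$

Membership in $P$ confines each of $F_t(\hat p_i)$ and $F_t(\hat q)$ to an interval of length $O(1/T)$ that does not depend on $t$. It therefore confines $(F_t(\hat q)-F_t(\hat p_1))/\delta$ to an interval of length $O(1/(T\delta))$. By Lemma 5(ii), the tuple contributes to $\mathbf E\,\mathcal N$ at most a constant times
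$$\rho^{-L}T^{-k-1}\delta^{-1}\lesssim\rho^{-L}T^{-k-1}\frac R{|q-p_1|}.$$
There are $O(T^k)$ choices of $(p_1,\dots,p_k)$, and $\sum_{0<|v|\le CR\tau}|v|^{-1}\lesssim(R\tau)^{d-1}$ for $v\in\mathbb Z^d$. Since $R^d=T$, the bound follows. ∎

### 3.4 Deleting close pairs

Let $M=L+N+1$, and choose
$$\rho=R^{-1/(M(L+1)+1)},\qquad\tau=\rho^M .$$
Then $\tau\ge R^{-1}$ and
$$\tau^{-L-1}R^{-1}=\rho,\qquad\rho^{-L}\tau^{d-1}\le\rho,\qquad\rho^{-N(d-1)}\tau^{d-1}\le\rho .\tag{6}$$
In particular, Lemma 6 has error $O(\rho)$ at both separation scales $\rho$ and $\tau$.

Fix a smooth $\sigma:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\psi_\rho(\theta)=\prod_{i<j}\sigma(|\theta_i-\theta_j|/\rho)$, and define $\psi_\tau$ likewise. Let
$$P^*=\{p\in P:\ |\hat p-\hat q|>2\rho\text{ for all }q\in P\setminus\{p\}\}.$$
Then $\#P^*\lesssim\rho^{-(d-1)}$ for all $t$ and $E$. For $1\le k\le r$ define
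$$W_k=\sum_{p_1,\dots,p_k\in P}\psi_\rho(\hat p_1,\dots,\hat p_k)\prod_ig_{p_i},\qquad W_k^*=\sum_{\substack{p_1,\dots,p_k\in P^*\\\text{distinct}}}\prod_ig_{p_i}.$$
Clearly $W_k^*\le W_k$.

**Lemma 8.** *Uniformly for $E\in[T,2T]$, we have $\mathbf E(W_k-W_k^*)\lesssim\rho$.*

*Proof.* For $2\le l\le N$, let $\mathcal N_l$ count the $2\tau$-separated $l$-tuples in $P$ that have two directions within $2\rho$ of each other. For each pair $i<j$, apply Lemma 6 at scale $\tau$ with $g^+$ and
$$\psi=\psi_\tau\cdot\big(1-\sigma(|\theta_i-\theta_j|/(2\rho))\big).$$
The main term is $O(\rho^{d-1})$, so $\mathbf E\,\mathcal N_l\lesssim\rho$.

Now $W_k-W_k^*$ is at most the number of $\rho$-separated $k$-tuples in $P$ with an entry outside $P^*$. That entry has a neighbour $q\in P$ whose direction is within $2\rho$ of its own. There are three cases.

1. If $q$ belongs to the tuple, the tuple is counted by $\mathcal N_k$.
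2. If $q$ does not belong to the tuple and the enlarged tuple is $2\tau$-separated, the enlarged tuple is counted by $\mathcal N_{k+1}$.
3. Otherwise $\hat q$ is within $2\tau$ of some $\hat p_i$, with $q\ne p_i$. Up to reordering, the enlarged tuple is counted in Lemma 7.

The claim follows from (6). ∎

**Lemma 9.** *For $1\le k\le r$, we have $\mathbf E(\langle W_k^*\rangle-I^k)^2\lesssim\rho$.*

*Proof.* The function $I$ is smooth in $t$. Apply Lemma 6 with the weight $\chi I^k$ in place of $\chi$. Since $\psi_\rho=1$ outside a set of measure $O(\rho^{d-1})$, Lemma 8 gives
$$\mathbf E\big[I^k\langle W_k^*\rangle\big]=\mathbf E\,I^{2k}+O(\rho).\tag{7}$$

For two energies $E,E'$, let $\mathcal C(E,E')$ count the pairs $(p,p')\in P(t,E)\times P(t,E')$ with $|\hat p-\hat p'|\le2\tau$. Write $g'_p$ for $g_p$ at energy $E'$. Then
$$W_k^*(E)W_k^*(E')\le\sum_{\mathbf p,\mathbf p'\in\Lambda^k}\psi_\tau(\hat{\mathbf p},\hat{\mathbf p}')\prod_ig_{p_i}g'_{p_i'}+C\rho^{-N(d-1)}\,\mathcal C(E,E').$$
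Indeed, if $\mathcal C=0$, every $2k$-tuple contributing on the left has $\psi_\tau=1$. If $\mathcal C\ge1$, use the bound on $\#P^*$.

By Lemma 6, the first term has $\mathbf E$-integral at most $\mathbf E\,I^{2k}+O(\rho)$.

For the second term, $\tau\ge1/R$ implies that there are $O(T^2\tau^{d-1})$ pairs of lattice points of norm $\asymp R$ with directions within $2\tau$. For fixed $t$, each pair is counted on a set of $(E,E')$ of area $O(1)$. So the average of $\mathcal C$ over $[T,2T]^2$ is $O(\tau^{d-1})$. By (6),
$$\mathbf E\langle W_k^*\rangle^2\le\mathbf E\,I^{2k}+O(\rho).$$
Together with (7), this proves the lemma. ∎

### 3.5 Conclusion

Let $T_j=e^{\sqrt j}$. Since $\rho$ is a fixed negative power of $T$, we have $\sum_j\rho(T_j)<\infty$. By Lemmas 8 and 9, for almost every $t$ with $\chi(t)>0$,
$$\langle W_1-W_1^*\rangle\to0,\qquad\langle W_k^*\rangle\to I^k\quad(1\le k\le r)$$
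along the sequence $T_j$.

Put $Z^*=\prod_{p\in P^*}(1-g_p)$ and $W_0^*=1$. By (4) and the Bonferroni inequalities,
$$|Z-Z^*|\le W_1-W_1^*,\qquad\Big|Z^*-\sum_{k<r}\frac{(-1)^kW_k^*}{k!}\Big|\le\frac{W_r^*}{r!}.$$
This proves (5) along $T_j$. Since $0\le Z\le1$ and $T_{j+1}/T_j\to1$, it holds as $T\to\infty$ without restriction. Countably many choices of $\chi$ exhaust $\mathcal B$. Theorem 3 follows. ∎

## 4. Proof of Theorem 1

The reduction of these spectra to lattice problems is classical [CdV, KMS]. We prove the version we need.

Case (b) has the form (2), with $X=(0,\ell)$, $Y=\mathbb R/2\pi\mathbb Z$, $U=a^2$, $V=0$, $\alpha=f/a$ and $\beta=1$. We treat the three cases together. With $\partial_X=\alpha^{-1}\partial_x$ and $\partial_Y=\beta^{-1}\partial_y$, for every constant $c$,
$$(U+V)(h^2\Delta+1)=(h^2\partial_X^2+U-c)+(h^2\partial_Y^2+V+c).\tag{8}$$

### 4.1 Actions

From the interval $(-\max V,\max U)$ remove the finitely many critical and boundary values of $U$ and $-V$. On each remaining open interval, the components of $\{U>c\}$ and of $\{V>-c\}$ form finitely many smooth families. A *branch* $b$ consists of such an interval, one family $X_c$, and one family $Y_c$.

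An endpoint of $X_c$ at which $U=c$ is a *turning point*, and $U'\ne0$ there. Put $e_X=2$ if $X_c$ is a circle and $e_X=1$ otherwise. Make the same definitions for $Y$. The actions of the branch are
$$A(c)=\frac1{\pi e_X}\int_{X_c}\sqrt{U-c}\;\alpha\,dx,\qquad B(c)=\frac1{\pi e_Y}\int_{Y_c}\sqrt{V+c}\;\beta\,dy .$$
Substituting $U-c=z^2$ near the turning points shows that $\alpha\mapsto A$ is a continuous linear map into the smooth functions of $c$. The same holds for $\beta\mapsto B$.

We have $A,B>0$ and $A'<0<B'$, so $J=AB'-A'B>0$. Thus $(\lambda,c)\mapsto\lambda(A(c),B(c))$, for $\lambda>0$, is a diffeomorphism onto an open cone. On this cone define
$$F\big(\lambda A(c),\lambda B(c)\big)=\lambda^2 .$$
Take one circle $S_b$ for each branch, and let $\mathcal G_\omega\cap S_b$ be the set of directions in its cone. By the implicit function theorem, $\mathcal G$ is open and $F$ has the regularity required in Section 2, with $d=2$.

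The measure $\nu_b=\nu_\omega(\mathcal G_\omega\cap S_b)$ is the area of $\{F\le1\}$ in the cone. Hence
$$\nu_b=\frac12\int J\,dc=\frac1{4\pi^2e_Xe_Y}\int\!\!\iint_{X_c\times Y_c}\frac{(U+V)\,\alpha\beta}{\sqrt{(U-c)(V+c)}}\,dx\,dy\,dc .\tag{9}$$
Since $\int_{-V}^U((U-c)(V+c))^{-1/2}dc=\pi$, we obtain
$$\sum_be_Xe_Y\,\nu_b=\frac{\mathrm{Area}}{4\pi}.\tag{10}$$

### 4.2 Nondegeneracy

**Lemma 10.** *This family satisfies (ND).*

*Proof.* Let a dot denote the variation with respect to $(\alpha,\beta)$. At the point $(A,B)$ we have $\nabla F=2(B',-A')/J$. Differentiating $F(A,B)=1$ shows that, at the direction corresponding to $c$,
$$\dot F=-\frac{2\,(B'\dot A-A'\dot B)}{J\,(A^2+B^2)}.\tag{11}$$
The coefficients of $\dot A$ and $\dot B$ are smooth and nowhere zero.

Suppose that a distribution with nonempty finite support annihilates all $\partial_{\omega_j}F$. By density and continuity, it annihilates $\dot F$ for every admissible variation. Its support corresponds to distinct triples $(c_i,X_i,Y_i)$.

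Take $\dot\beta=0$, and take $\dot\alpha$ supported in the interior of $X$, away from the turning points of the $X_i$. We may then differentiate $\dot A$ in $c$ under the integral sign. Since $\dot\alpha$ is otherwise arbitrary, (11) yields a finite relation
$$\sum_i\mathbf 1_{X_i}(x)\sum_{l\ge0}\gamma_{il}\,(U(x)-c_i)^{1/2-l}=0\tag{12}$$
away from the turning points. For each $i$, some $\gamma_{il}$ is nonzero.

Suppose that $X_i$ has a turning point $x_0$. Then $c_i=U(x_0)$, so $V+c_i>0$ everywhere and $Y_i=Y$. Thus $x_0$ determines the whole triple, and every other summand of (12) is smooth near $x_0$. But a nontrivial combination of the powers $z^{1/2-l}$ is not smooth up to $z=0$. This is a contradiction, so every $X_i$ equals $X$.

In case (b) every $X_c$ has turning points, and we are done. In cases (a) and (c), varying $\beta$ shows in the same way that every $Y_i$ equals $Y$. The $c_i$ are then distinct and smaller than $\min U$.

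Since $U$ is not constant, (12) says that $\sum_{i,l}\gamma_{il}(u-c_i)^{1/2-l}$ vanishes for $u$ in an interval. By analyticity it vanishes for all $u>\max_ic_i$. Its singularity at $u=\max_ic_i$ gives the same contradiction. ∎

### 4.3 Quasimodes

Fix a metric and a branch.

**Lemma 11.** *There are a smooth function $A_2(c)$ and a constant $\mu_X$ with the following property. Let $c$ range over a compact subinterval, let $h$ be small, and suppose that*
$$A(c)+h^2A_2(c)\in h(\mathbb Z+\mu_X).$$
*Then there is an $e_X$-dimensional space of smooth functions $u$ on $X$ on which*
$$\|(h^2\partial_X^2+U-c)u\|\le Ch^3\|u\|$$
*in $L^2(\alpha\,dx)$. These functions vanish on $\partial X$ in case (a), and are supported in a fixed compact subset of $X$ in case (b). The constant $\mu_X$ is $-\frac14$ times the number of turning points of $X_c$. The analogous statement holds on $Y$, with $B$, $B_2$ and $\mu_Y$.*

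*Proof.* This is the Liouville–Green–Langer construction [O]. Use $\int\alpha\,dx$ as the coordinate, and put $q=U-c$. For a function $\zeta$ with $\zeta'>0$ set $\mathcal S\zeta=(\zeta')^{1/2}((\zeta')^{-1/2})''$. If $h^2w''(z)+z^\epsilon w(z)=0$ with $\epsilon\in\{0,1\}$, then $u=(\zeta')^{-1/2}w(\zeta)$ satisfies
$$h^2u''+(\zeta^\epsilon\zeta'^2-h^2\mathcal S\zeta)\,u=0.\tag{13}$$

*Inside $X_c$.* Let $\varphi=\varphi_0+h^2\varphi_2$, where $\varphi_0'=\sqrt q$ and $2\varphi_0'\varphi_2'=\mathcal S\varphi_0$. By (13), the functions $(\varphi')^{-1/2}e^{\pm i\varphi/h}$ solve $h^2u''+qu=O(h^4)$ on compact subsets of $X_c$.

If $X_c$ is a circle, these two functions are periodic when $\int\varphi'\in2\pi h\mathbb Z$, and they are asymptotically orthogonal. This proves the lemma in that case. Assume now that $X_c$ is an interval with left endpoint $x_-$.

*A wall.* If $x_-$ is not a turning point, use $(\varphi')^{-1/2}\sin(\varphi_-/h)$, where $\varphi_-=\int_{x_-}^x\varphi'$.

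*A turning point.* Define $\zeta_0$ by $\frac23\zeta_0^{3/2}=\int_{x_-}^x\sqrt q$. It extends smoothly across $x_-$, with $\zeta_0'>0$ and $\zeta_0\zeta_0'^2=q$. Write $\mathcal S\zeta_0/\zeta_0'^2=k(\zeta_0)$, and put
$$\zeta_2=\int_0^1k(s^2\zeta_0)\,ds,\qquad\zeta=\zeta_0+h^2\zeta_2 .$$
Then $\zeta_0'^2\zeta_2+2\zeta_0\zeta_0'\zeta_2'=\mathcal S\zeta_0$. By (13), the function
$$u=\sqrt\pi\,h^{-1/6}(\zeta')^{-1/2}\operatorname{Ai}(-h^{-2/3}\zeta)$$
satisfies $h^2u''+qu=O(h^4)u$ near $x_-$. It is exponentially small at a small fixed distance to the left of $x_-$, where we cut it off.

To the right we use the standard expansion
$$\sqrt\pi\,z^{1/4}\operatorname{Ai}(-z)=\sin\Big(\tfrac23z^{3/2}+\tfrac\pi4-\tfrac5{48}z^{-3/2}\Big)+O(z^{-3}),$$
whose remainder has derivative $O(z^{-5/2})$ [O, Ch. 11]. On a small fixed interval inside $X_c$ it gives
$$u=(\varphi')^{-1/2}\sin\Big(\frac{\varphi_-}h+\frac\pi4\Big)+O(h^2),\qquad\varphi_-=\tfrac23\zeta_0^{3/2}+h^2\Big(\zeta_0^{1/2}\zeta_2-\tfrac5{48}\zeta_0^{-3/2}\Big),$$
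and the remainder has derivative $O(h)$. The identity $\mathcal S\varphi_0=\mathcal S\zeta_0+\frac5{16}\zeta_0'^2\zeta_0^{-2}$ shows that $\varphi_-'=\varphi'$. So we can glue $u$ to the interior solution with a cutoff, at a cost of $O(h^3)$ in the equation.

*Matching.* The right endpoint similarly gives a phase $\varphi_+$ with $\varphi_+'=-\varphi'$. The sum $\varphi_-+\varphi_+$ is independent of $x$ and has the form $\pi(A(c)+h^2A_2(c))$, with $A_2$ smooth. The stated quantization condition makes the two interior sine solutions agree up to sign. The resulting function has norm bounded below. ∎

Give the branch $b$ the lattice $\mathbb Z^2+\mu_b$ with $\mu_b=(\mu_X,\mu_Y)$. This shift does not depend on $\omega$.

Let $r_b=e_Xe_Y$ in cases (a) and (c). In case (b), the quasimodes on $Y$ are multiples of $e^{\pm imy}$ with $m>0$. We keep only $e^{imy}$, set $r_b=1$, and restrict the Laplacian to angular momenta $m\ge0$.

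Let $\kappa=\mathrm{Area}/4\pi$ in (a) and (c), and $\kappa=\mathrm{Area}/8\pi$ in (b). Weyl's law and (10) give
$$\#\{\lambda_j\le T\}\sim\kappa T,\qquad\kappa=\sum_br_b\nu_b .\tag{14}$$
In (b) this uses the standard fact that the one-dimensional problem with $m=0$ has $O(\sqrt T)$ eigenvalues below $T$.

**Lemma 12.** *There is a smooth function $G$ on $\mathcal G_\omega$ such that the following holds for every compact $K\subset\mathcal G_\omega$. If $p\in\Lambda$ is large and $\hat p\in K\cap S_b$, then at least $r_b$ eigenvalues lie within $O_K(1/|p|)$ of*
$$\tilde\lambda_p=F(p)+G(\hat p).$$

*Proof.* Put $z=h^{-1}(A(c),B(c))$ and $\mathbf v(z)=h(A_2(c),B_2(c))$. The map $\mathbf v$ is smooth and homogeneous of degree $-1$. Both quantization conditions hold if $z+\mathbf v(z)=p$.

For large $p$, the contraction principle gives a solution $z=p-\mathbf v(p)+O(|p|^{-3})$. For this solution,
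$$h^{-2}=F(z)=F(p)+G(\hat p)+O(|p|^{-2}),\qquad G=-\nabla F\cdot\mathbf v .$$
Take tensor products of the functions in Lemma 11. On their supports, $U+V$ is bounded above and below. By (8), we get an $r_b$-dimensional subspace of the domain of $\Delta$ on which $\|(\Delta+h^{-2})u\|\le Ch\|u\|$. The spectral theorem completes the proof. ∎

No uniformity in $\omega$ is needed in Lemma 12.

### 4.4 From quasimodes to the spectrum

By Lemma 10 and Theorem 3, almost every $\omega$ satisfies (3). Fix such an $\omega$ and a small $\varepsilon>0$. Choose a finite union of closed arcs $K\subset\mathcal G_\omega$ with $\nu_\omega(\mathcal G_\omega\setminus K)<\varepsilon$. The constants in $O(\varepsilon)$ below are independent of $K$ and $\varepsilon$. The *upper density* of a list of numbers is the limit superior of $T^{-1}$ times the number of its entries below $T$.

The shear $(s,\theta)\mapsto(s+G(\theta),\theta)$ is a homeomorphism of $\mathbb R\times\mathcal G_\omega$ that preserves $ds\,d\nu_\omega$. So (3) also holds with $\tilde\lambda_p$ in place of $F(p)$. This has two consequences.

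* The list $(\tilde\lambda_p)_{\hat p\in K}$ is Poissonian of density $\nu_\omega(K)\le\kappa$.
* Let $\mathcal L$ be the list in which each $\tilde\lambda_p$ is repeated $r_b$ times. Its local limit is $\sum_br_b\Pi_{\nu_\omega(K\cap S_b)}$, with independent summands. Its density is $\kappa-O(\varepsilon)$.

By (1), the $\tilde\lambda_p$ lying within $2\varepsilon$ of some $\tilde\lambda_q$, with $q\ne p$ and $\hat q\in K$, have upper density $O(\varepsilon)$. Discard them, together with finitely many small $p$.

The intervals $[\tilde\lambda_p-\varepsilon,\tilde\lambda_p+\varepsilon]$ around the remaining values are disjoint. By Lemma 12, each contains at least $r_b$ eigenvalues. We can therefore match the remaining entries of $\mathcal L$ injectively to eigenvalues, moving each by at most $\varepsilon$. By (14), the unmatched eigenvalues have upper density $O(\varepsilon)$.

Let $g:\mathbb R\to[0,1]$ be Lipschitz with compact support. By (4),
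$$\limsup_{T\to\infty}\frac1T\int_0^T\Big|\prod_j\big(1-g(\lambda_j-E)\big)-\prod_{\lambda\in\mathcal L}\big(1-g(\lambda-E)\big)\Big|\,dE=O_g(\varepsilon).$$
Letting $\varepsilon\to0$ yields
$$\frac1T\int_0^T\prod_j\big(1-g(\lambda_j-E)\big)\,dE\longrightarrow\exp\Big(-\sum_b\nu_b\int\big(1-(1-g)^{r_b}\big)\,ds\Big).$$
By (4) and (14), this extends to continuous $g$. Hence the spectrum has local limit $\sum_br_b\Pi_{\nu_b}$, with independent summands.

In cases (a) and (b), every $r_b$ equals $1$, so the limit is $\Pi_\kappa$.

In case (c), at least one of $X_c,Y_c$ is the whole circle, because $\min U+\min V>0$. Both are whole circles exactly when $-\min V<c<\min U$. So $r_b=4$ on that branch and $r_b=2$ on all others. Formulas (9) and (10) give the stated values of $\kappa_4$ and $\kappa_2$. This proves Theorem 1. ∎
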